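\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
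\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\OSp}{\mathrm{OSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\form}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Multiplicity one for supergroups]{Multiplicity one theorems for classical Lie supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a general linear, unitary or orthosymplectic Lie supergroup, real or complex, and let $H$ be the standard subsupergroup of corank one. We prove that an irreducible Casselman--Wallach representation of $H$ occurs at most once as a quotient of an irreducible Casselman--Wallach representation of $G$. This extends the multiplicity one theorems of Aizenbud--Gourevitch and Sun--Zhu to supergroups. The statement on invariant distributions that underlies those theorems is false for supergroups. We show that it holds for distributions that are finite under the centre of the enveloping algebra of the even part. As a by-product, we determine the contragredient of every irreducible Casselman--Wallach representation of $G$.
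\end{abstract}

\maketitle

\section*{Introduction}

The multiplicity one theorems are among the basic facts about infinite-dimensional representations of the classical groups. They assert that an irreducible representation of $\GL_{n+1}$, $\U_{n+1}$ or $\mathrm O_{n+1}$ over a local field admits, up to scalars, at most one equivariant map to a given irreducible representation of $\GL_n$, $\U_n$ or $\mathrm O_n$. Expected by Bernstein and Rallis since the 1980s, they were proved over $p$-adic fields by Aizenbud--Gourevitch--Rallis--Schiffmann \cite{agrs}. Over $\R$ and $\C$, they are due to Aizenbud--Gourevitch \cite{ag} for general linear groups, and to Sun--Zhu \cite{sz} in general. They are the starting point of the Gan--Gross--Prasad conjectures \cite{ggp}.

For Lie supergroups, the setting in which to ask the same question was provided by Alldridge \cite{all}. He showed that every Harish-Chandra supermodule has a unique smooth globalisation of moderate growth, and he derived a Gel'fand--Kazhdan criterion for these Casselman--Wallach representations. He left open the problem of finding non-trivial pairs of supergroups for which multiplicity one can be proved in this way. As difficulties, he named the failure of semisimplicity and the modules of type $Q$. Restriction to the underlying Lie groups only shows that the multiplicities for classical pairs are finite. Explicit branching rules are available for special finite-dimensional modules, such as the polynomial \cite{cpt} and the unitary \cite{gz} modules of $\mathfrak{gl}(m|n)$. In the algebraic category, there is also Sherman's theory of spherical supervarieties, whose coordinate rings have multiplicity-free socles \cite{she}. We know of no earlier multiplicity one theorem for general infinite-dimensional representations of these supergroups.

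We prove such a theorem for the super versions of all five classical series.

\begin{ThA}
Let $(G,H)$ be one of the pairs
\begin{gather*}
\bigl(\GL(m+1|n,\R),\GL(m|n,\R)\bigr),\qquad\bigl(\GL(m+1|n,\C),\GL(m|n,\C)\bigr),\\
\bigl(\U(p+1,q|r,s),\U(p,q|r,s)\bigr),\\
\bigl(\OSp(p+1,q|2n,\R),\OSp(p,q|2n,\R)\bigr),\qquad\bigl(\OSp(m+1|2n,\C),\OSp(m|2n,\C)\bigr).
\end{gather*}
Let $\pi$ and $\rho$ be irreducible Casselman--Wallach representations of $G$ and $H$, respectively. Then the space of $H$-invariant continuous bilinear forms on $\pi\times\rho$ has dimension at most one. In particular,
\[
\dim\Hom_H(\pi,\rho)\leqslant1.
\]
\end{ThA}

Here, complex supergroups are regarded as real ones, the group underlying $\OSp$ contains the full orthogonal group, and even and odd maps are counted together. No assumption of unitarity or typicality is made. For $\GL$ and $\U$, the even and odd dimensions may be interchanged, so the pairs $(\GL(m|n+1),\GL(m|n))$ and their unitary analogues are included.

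For Lie groups, multiplicity one is deduced from the theorem that \emph{every} distribution on $G$ that is invariant under conjugation by $H$ is fixed by a certain anti-automorphism $\sigma$. For supergroups, this is false, already for $\GL(2|1,\C)$ (Example~\ref{ex:false}). The following statement takes its place.

\begin{ThB}
Let $(G,H)$ be as in Theorem A, and let $Z(\fg_\ev)$ be the centre of the enveloping algebra of the even part of the Lie superalgebra of $G$. There is an anti-automorphism $\sigma$ of $G$, preserving $H$, that fixes every generalised function on $G$ which is $Z(\fg_\ev)$-finite and invariant under conjugation by $H$.
\end{ThB}

The criterion in Ref.~\cite{all} is formulated with the centre of $\mathfrak U(\fg)$. Our proof needs the centre of the even part, under which matrix coefficients are also finite. Besides Theorem A, we obtain from Theorem B that the contragredient of an irreducible representation of $G$ is, up to parity, its twist by $g\mapsto\sigma(g)^{-1}$ (Theorem~\ref{th:dual}).

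\medskip\noindent
Theorem B (Corollary~\ref{cor:B}) uses finiteness only through a microlocal consequence. Let $L$ be the factor of $G_0$ that acts on the odd part of the defining module. Then the wave front set is nilpotent in the direction of $L$. This property survives Harish-Chandra descent. Moreover, it allows us to separate the even from the odd eigenvalues (Proposition~\ref{prop:descent}), which removes the source of the counterexample. What remains are purely even problems, which are solved in Ref.~\cite{sz}, purely odd problems, and the nilpotent cone of an orthosymplectic superalgebra.

The last two need new arguments, because the odd variables spoil the eigenvalue estimates of the even theory. In the purely odd case, we use Lusztig's classification of cuspidal local systems. On the one symplectic orbit that it leaves, the estimate turns into an equality, and this is just enough (Proposition~\ref{prop:cusp}). In the orthosymplectic case, we replace the estimate by a computation of conormal spaces, which does not involve the odd variables at all (Subsection~\ref{sub:proof}).

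Several ingredients are taken from the even theory. The uniform description by Hermitian modules, the automorphisms $\eta_t$, and the computation of the Euler operator on a transversal slice follow Sun--Zhu \cite{sz}, who build on Ref.~\cite{agrs}. Playing off the support against the singular support is an idea of Aizenbud--Gourevitch \cite{ag}. Nilpotent singular support as a substitute for finiteness under the centre is familiar from character sheaves \cite{mv}. In Section~\ref{sec:mult}, we deduce Theorem A (Theorem~\ref{th:mult}) by the method of Gel'fand--Kazhdan \cite{gk}, in the form given to it in Refs.~\cite{sz-gk,all}.

We do not treat Fourier--Jacobi models, covering groups, or the queer and periplectic series, and we do not decide when the multiplicity is equal to one.

\section{Classical supergroups}

This section fixes our analytic conventions, and describes the supergroups of Theorem A and their anti-automorphisms in a uniform way.

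\subsection{Preliminaries and notation}

We follow the conventions of \cite[Section 1]{all}. Thus, supermanifolds are \emph{cs} manifolds, $X_0$ is the manifold underlying $X$, and a Lie supergroup $G$ is determined by $G_0$ and its complex Lie superalgebra $\fg$. A real super-vector space $V$ is regarded as a supermanifold with underlying manifold $V_\ev$. Every even automorphism of $V_\C=V\otimes_\R\C$ that preserves $V_\ev$ acts on this supermanifold. Formulae on supermanifolds are to be read in the sense of the functor of points.

We shall use Koszul's isomorphism $\mathcal O_G\cong\mathcal C^\infty_{G_0}\otimes\bigwedge\fg_\od^*$, recalled in \cite[Section 2.1]{all}. In this description, left translations by $G_0$ act on the first factor only. Right translations act on both factors, on the second one through $\Ad$.

A \emph{generalised function} on $X$ is a continuous linear functional on the compactly supported Berezinian densities. In a chart with odd coordinates $\vartheta_i$, it is a finite sum $T=\sum_IT_I\vartheta^I$, where the components $T_I$ are ordinary generalised functions. The support $\supp T\subseteq X_0$ and the wave front set $\WF(T)\subseteq T^*X_0\setminus0$ are the unions of those of the $T_I$. They are well-defined, since a change of chart acts on the components by a diffeomorphism and by differential operators. On a super-vector space, $T$ is \emph{tempered} if its components are.

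The following facts reduce in charts to standard ones \cite[Chapters 2, 6, 8]{hor}.
\begin{enumerate}
\item[(G1)] Let $G$ act on $X$. We call a subsupermanifold $S$ a \emph{slice} if $G\times S\to X$ is a submersion. The pullback of an invariant $T$ then has the form $1\otimes T|_S$. We have $\supp(T|_S)=S_0\cap\supp T$, and $\WF(T|_S)$ consists of the restrictions to $S_0$ of the covectors in $\WF(T)$. Restriction commutes with automorphisms of $X$ that normalise the action and preserve $S$.
\item[(G2)] Let $T'$ be obtained from $T$ on $X'\times X''$ by integration against a test density on $X''$. Then every covector in $\WF(T')$ is the first component of a covector in $\WF(T)$.
\item[(G3)] If the vector $(T_I)$ is annihilated by a differential operator with scalar principal symbol, then this symbol vanishes on $\WF(T)$. If $T$ is tempered and $p$ is a polynomial on $X_0$ that vanishes on $\supp T$, then a power of $p$ annihilates all $T_I$.
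\end{enumerate}

\begin{lemma}\label{lem:conormal}
Suppose that near a point $p\in\supp T$, the support of $T$ is contained in a submanifold $Z\subseteq X_0$. Then $\WF(T)$ contains every non-zero covector at $p$ that is conormal to $Z$.
\end{lemma}

\begin{proof}
Choose a component $u$ of $T$ with $p\in\supp u$, and coordinates $(x,y)$ in which $Z=\{y=0\}$. For a cut-off function $\chi$ with $\chi(p)\neq0$, the Fourier transform $\widehat{\chi u}(\xi,\eta)$ is a polynomial in $\eta$ for each $\xi$. If a covector $(0,\eta_0)\neq0$ were missing from the wave front set, then for suitable $\chi$, each of these polynomials would decay on an open cone. Hence $\chi u=0$, a contradiction.
\end{proof}

The next lemma is a case of a result in \cite[Appendix B]{ag-descent}.

\begin{lemma}\label{lem:tempered}
Let a real algebraic group act algebraically on finite-dimensional vector spaces $V$ and $W$. Let $\cN\subseteq V$ be a closed invariant semialgebraic set, all of whose orbits have $0$ in their closure. Then every equivariant $W$-valued generalised function $T$ on $V$ with support in $\cN$ is tempered.
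\end{lemma}

\begin{proof}
Let $\|g\|$ be the largest of the operator norms of $g^{\pm1}$ on $V$ and $W$. The function $x\mapsto\inf\{\|g\|:|gx|<1\}$ on $\cN$ is semialgebraic and locally bounded. It is therefore less than $R(x)=C(1+|x|)^N$ for some $C$ and $N$. Thus, the ball of radius $R(x)^{-1}$ about $x\in\cN$ is mapped into the ball of radius $2$ about $0$ by an element $g$ with $\|g\|\leqslant R(x)$. On the latter ball, $T$ has finite order. Equivariance yields an estimate of the same order on the former, with a constant that is polynomial in $|x|$. A partition of unity whose derivatives have polynomial bounds completes the proof.
\end{proof}

\subsection{Hermitian supermodules}

Let $(A,\tau)$ be one of the following real algebras with involution:
\[
(\R,\id),\quad(\C,\id),\quad(\C,\text{conjugation}),\quad(\R\times\R,\text{flip}),\quad(\C\times\C,\text{flip}).
\]
Every finite-dimensional commutative semisimple real algebra with involution is a product of such algebras. The first two are said to be of \emph{orthogonal type}, and the others of \emph{unitary type}. The space $\fu(A)=\{z\in A:z^\tau=-z\}$ is non-zero exactly in the unitary type.

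\begin{definition}[Hermitian supermodules]
A \emph{Hermitian supermodule} is a finitely generated graded $A$-module $E$ with a non-degenerate even form $\form\cdot\cdot:E\times E\to A$, which is $A$-linear in the first argument and satisfies
\[
\form uv=(-1)^{|u||v|}\form vu^\tau.
\]
The modules $E_\ev$ and $E_\od$ are free, and we put $\rk E=\dim_\R E/\dim_\R A$. We say that $E$ is \emph{pure} if $E_\ev=0$ or $E_\od=0$.
\end{definition}

Let $\U(E)$ be the isometry supergroup of $E$. Its real Lie superalgebra is
\[
\fu(E)=\bigl\{x\in\End_A(E):\form{xu}v+(-1)^{|x||u|}\form u{xv}=0\bigr\},
\]
and its underlying group is $\U(E_\ev)\times\U(E_\od)$. Throughout, we write
\[
L=\U(E_\od),\qquad\fl=\fu(E_\od).
\]
In the order of the list above, $\U(E)$ is $\OSp(p,q|2n,\R)$, $\OSp(m|2n,\C)$, $\U(p,q|r,s)$, $\GL(m|n,\R)$, or $\GL(m|n,\C)$. The pairs in Theorem A are those of the form
\begin{equation}\label{eq:pair}
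G=\U(E),\qquad H=\U(v_0^\perp),\qquad\text{where }v_0\in E_\ev,\ \form{v_0}{v_0}=1.
\end{equation}

\subsection{The anti-automorphism}

Extend $\tau$ and the form complex linearly to $A_\C$ and $E_\C$. As part of the data, we fix $c\in A_\C$ such that
\begin{equation}\label{eq:c}
c^2=-1,\qquad c^\tau=c,\qquad\text{and }c\in A\text{ if }(A,\tau)=(\C,\id).
\end{equation}
One may take $c=\sqrt{-1}\in A$ in the last case, and $c=1\otimes i$ otherwise.

There are $\tau$-semilinear real automorphisms $g_\ev$ of $E_\ev$ and $g_\od$ of $E_\od$ such that $\form{g_iu}{g_iv}=\form vu$; see \cite[Chapter 4]{mvw} and \cite[Section 2]{sz}. The operator $\hat g=g_\ev\oplus c\,g_\od$ on $E_\C$ is $\tau$-semilinear and satisfies
\[
\form{\hat gu}{\hat gv}=\form uv^\tau.
\]
Conjugation by $\hat g$ preserves $\fu(E)_\C$ and $\U(E)_0$. It therefore defines an automorphism $\theta$ of the \emph{cs} supergroup $\U(E)$. We put
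\[
\sigma(x)=\theta(x)^{-1}\ \text{ on }\U(E),\qquad\sigma(x)=-\theta(x)\ \text{ on }\fu(E),\qquad\sigma(v)=\hat gv\ \text{ on }E.
\]

Let $\cX$ stand for either $\U(E)$ or $\fu(E)$. The supergroup $\U(E)$ acts on $\cX\times E$, by conjugation on the first factor, and $\sigma$ normalises this action. We have $\hat g^2\in\U(E)_0$, and two choices of $(g_\ev,g_\od)$ differ by an element of $\U(E)_0$. So $\sigma$ induces an involution on the invariant generalised functions, which is independent of these choices.

In the situation of \eqref{eq:pair}, we choose $\hat g$ so that it fixes $v_0$. Then $\sigma$ preserves $H$, and restricts to the corresponding anti-automorphism of $H$. If $(A,\tau)=(\C,\id)$, the last condition in \eqref{eq:c} allows us to take $\hat g=1$.

\section{Descent}

We now introduce the class of generalised functions for which our main result holds, and show that it is stable under Harish-Chandra descent.

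\subsection{Tame generalised functions}

A point of $(\cX\times E)_0$ is a triple $(a,d,v)$. Here, $a$ acts on $E_\ev$, $d$ acts on $E_\od$, and $v\in E_\ev$. We identify the $d$-component of a covector at this point with an element $\zeta\in\fl$, by means of the real trace form and, in the group case, of left translation.

\begin{definition}[skew and tame generalised functions]
A generalised function $T$ on $\cX\times E$ is \emph{skew} if it is $\U(E)$-invariant and $\sigma^*T=-T$. It is \emph{tame} if, for every covector in $\WF(T)$, the $d$-component $\zeta$ is a nilpotent operator on $E_\od$. The same words apply to open subspaces, and tameness is defined in the same way on $\cX$ alone.
\end{definition}

Observe that $L$ acts on $(\cX\times E)_0$ through the variable $d$ only. In linear coordinates, or in Koszul's description, the invariance under $\fl$ is a system of first order equations with scalar symbols. By (G3), if $T$ is invariant, then
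\begin{equation}\label{eq:commute}
\zeta d=d\zeta\quad\text{for every covector in }\WF(T)\text{ over }(a,d,v).
\end{equation}

\subsection{Separation of eigenvalues}

Assume $E\neq0$. For $x\in\cX_0$ with semisimple part $s$, let $B=A[s]\subseteq\End_A(E)$, and set
\[
\nu(x)=\dim_\R B.
\]
The algebra $B$ is commutative and semisimple. It is stable under adjoints, so $\tau$ extends to an involution of $B$, with $s^\tau=s^{-1}$ in the group case and $s^\tau=-s$ in the Lie algebra case. The formula
\[
\tr_{B/\R}\bigl(b\form uv_B\bigr)=\tr_{A/\R}\form{bu}v\qquad(b\in B)
\]
defines a $B$-valued Hermitian form on $E$. Write $B=\prod_jA_j$, with each $A_j$ as in our list, and let $E=\bigoplus_jE_j$ be the corresponding decomposition into Hermitian supermodules. The centraliser of $s$ in $\U(E)$ is $\prod_j\U(E_j)$.

Endow $A_j$ with the image of $c$. If $A_j$ is of orthogonal type, then $s$ acts on $E_j$ by $\pm1$ or $0$, so that $A_j=A$. Hence, \eqref{eq:c} holds for all $j$. The sum of operators $\hat g_j$ for the $E_j$ is an operator $\hat g$ for $E$. With this choice, $\sigma$ fixes $s$, and acts on the centraliser as the product of the maps $\sigma_j$ attached to the $E_j$.

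Finally, we have $\dim A_j\geqslant\dim A$ and $\sum_j\rk E_j\cdot\dim A_j=\rk E\cdot\dim A$. Therefore,
\begin{equation}\label{eq:rank}
B\neq A\quad\Longrightarrow\quad\rk E_j<\rk E\ \text{ for all }j.
\end{equation}

\begin{proposition}[descent]\label{prop:descent}
Let $T\neq0$ be a skew and tame generalised function on $\cX\times E$. Choose $(x,v)\in\supp T$ with $\nu(x)$ maximal, and let $A_j$, $E_j$ be attached to $x$ as above. Then:
\begin{enumerate}
\item If $A_j$ is of unitary type, then $E_j$ is pure.
\item For some $j$, there is a non-zero skew and tame generalised function on $\fu(E_j)\times E_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega_j\subseteq\fu(E_j)$ be the open subspace lying over those $y\in\fu(E_j)_\ev$ whose eigenvalues have modulus less than $\varepsilon$. On $\Omega=\prod_j\Omega_j$, put $\iota(y)=s\exp y$ or $\iota(y)=s+y$, according to the meaning of $\cX$.

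The eigenspaces of $B$ in $E_\C$ are distinguished by the character of $A$ together with the eigenvalue of $s$. For small $\varepsilon$ and $y\in\Omega_0$, the eigenvalues of $\iota(y)$ still distinguish them. This has three consequences.
\begin{itemize}
\item The element $s$ is a polynomial in $\iota(y)$ with coefficients in $A_\C$.
\item The operator $\Ad\iota(y)-1$, respectively $\ad\iota(y)$, is invertible on the quotient $\fu(E)/\bigoplus_j\fu(E_j)$. So $\iota(\Omega)\times E$ is a slice.
\item We have $\nu(\iota(y))\geqslant\nu(x)$, with equality only if the semisimple part of $y$ lies in $B$.
\end{itemize}

Let $T_s$ be the restriction of $T$ to the slice, viewed on $\Omega\times E$. It is non-zero, since $x=\iota(y)$ for a nilpotent $y$. It is invariant under $\prod_j\U(E_j)$, and it changes sign under $\prod_j\sigma_j$. By the maximality of $\nu(x)$, on the support of $T_s$ we have
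\begin{equation}\label{eq:support}
y_j\in\fu(A_j)+\{\text{nilpotent elements}\}\quad\text{for all }j.
\end{equation}

We claim that $T_s$ is tame. Take a covector in $\WF(T)$ over $(\iota(y),v')$. By \eqref{eq:commute}, its component $\zeta$ commutes with $\iota(y)$, and hence with $s$ and $y$. Thus, $\zeta$ lies in $\bigoplus_j\fu(E_{j,\od})$, and the transpose of the differential of $\exp$ at $y$ fixes it. So the restricted covector has the same $d$-component $\zeta$, and the claim follows from (G1).

Suppose that $A_j$ is of unitary type and that $E_j$ is not pure. Choose $0\neq z\in\fu(A_j)$. By \eqref{eq:support}, the linear function
\[
y\longmapsto\frac{\tr_\R(zy|_{E_{j,\ev}})}{\dim_\R E_{j,\ev}}-\frac{\tr_\R(zy|_{E_{j,\od}})}{\dim_\R E_{j,\od}}
\]
vanishes on $\supp T_s$. By Lemma~\ref{lem:conormal}, its differential occurs in $\WF(T_s)$. The $d$-component of this differential acts on $E_{j,\od}$ as a non-zero multiple of $z$, which is not nilpotent. This contradiction proves (1).

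Since $T_s$ is not fixed by $\prod_j\sigma_j$, we have $T_s-\sigma_j^*T_s\neq0$ for some $j$. Integrate this difference against a suitable test density on the other factors. By (G2), we obtain a non-zero skew and tame generalised function on $\Omega_j\times E_j$, whose support satisfies \eqref{eq:support}.

If $A_j$ is of orthogonal type, then $y_j$ is nilpotent on the support. The support is thus closed in $(\fu(E_j)\times E_j)_0$, and we extend by zero. Otherwise, $E_j$ is pure, and $\tr_{A_j}(y_j)$ is invariant under $\U(E_j)$ and $\sigma_j$. Multiplication by a suitable cut-off function of $\tr_{A_j}(y_j)$ makes the support closed, and we extend by zero as before.
\end{proof}

\section{Cuspidal generalised functions}

The purely odd case will lead us to vector-valued generalised functions which, together with their Fourier transforms, have nilpotent support. We analyse them by means of the following known result.

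\begin{theorem}[Lusztig, Mirkovi\'c]\label{th:lusztig}
Let $\mathsf S$ be a connected complex semisimple group, and $N$ a simple $\mathsf S$-equivariant $D$-module on its Lie algebra. If both $N$ and its Fourier transform are supported in the nilpotent cone, then $N$ is the minimal extension of a cuspidal local system on a nilpotent orbit.

The cuspidal local systems of a product are the exterior products of those of the factors. The group $\PGL_r(\C)$, $r\geqslant2$, has none. The group $\Sp_{2n}(\C)$ has one only if $2n=k(k+1)$ for some $k$, and its orbit then has Jordan type $(2k,2k-2,\dotsc,2)$.
\end{theorem}

For the first part, see Refs.~\cite{lus-fourier,mir}, or \cite{gun} for an account in terms of $D$-modules. The classification is in \cite[Section 10 and Corollary 12.4]{lus}.

In the rest of this section, assume that $E=E_\od$ has rank at least $2$. Then $\U(E)=L$ is a Lie group, and $\fl=\fu(A)\oplus\fs$, where $\fs=[\fl,\fl]$. The invariant generalised functions on $\fs\times E$ are the $L$-equivariant generalised functions on $\fs$ with values in $W=\bigwedge E_\C^*$. Let $\cC$ be the space of those that are tempered and, together with their Fourier transforms along $\fs$, are supported in the nilpotent cone.

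\begin{proposition}\label{prop:cusp}
If $(A,\tau)\neq(\C,\id)$, then $\cC=0$. If $(A,\tau)=(\C,\id)$, then $T(-d)=T(d)$ for all $T\in\cC$.
\end{proposition}

\begin{proof}
Let $0\neq T\in\cC$. In the orthogonal type, let $\mathsf S$ be the complexification of $L$, which is $\Sp_{2n}(\C)$ or its square. In the unitary type, let $\mathsf S$ be the adjoint group of $\fs_\C$, which is $\PGL_r(\C)$ or its square. In the latter case, $T$ takes values in the vectors fixed by the centre of $L$, and this centre is Zariski dense in that of the complexification. So in both cases, $T$ takes values in an algebraic representation $W'$ of $\mathsf S$.

The components of $T$ generate a module $N$ over the Weyl algebra $D$ of $\fs_\C$. It is a quotient of $D\otimes_{\mathfrak U(\fs_\C)}W'^*$, and is therefore $\mathsf S$-equivariant. By (G3), its support is the Zariski closure of $\supp T$, and both $N$ and its Fourier transform are supported in the nilpotent cone. As there are only finitely many nilpotent orbits, $N$ has finite length. Theorem~\ref{th:lusztig} applies to each of its composition factors.

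This excludes the unitary type. In the orthogonal type, it shows that $\rk E=k(k+1)$. Moreover, let $\cO\subseteq\fs$ be the set of elements of Jordan type $(2k,\dotsc,2)$. Then $\supp T$ is contained in the Zariski closure of $\cO$, and meets $\cO$.

From now on, dimensions are taken over $A$. Let $e\in\cO$, and extend it to an $\mathfrak{sl}_2$-triple $(e,h,f)$. The restriction $T_e$ of $T$ to the slice $e+\fs^f$ is supported at $e$. By what we have just shown, an element of $\cC$ is determined by its restrictions $T_e$, where $e$ runs through representatives of the finitely many $L$-orbits in $\cO$.

Let $\cE$ be the Euler operator on $\fs$; for $A=\C$, we mean the holomorphic one. For $t\in A$ near $1$, we have
\[
t(e+x)=\Ad(t^{h/2})\bigl(e+t^{1-\ad h/2}x\bigr).
\]
Choose coordinates $x_1,\dotsc,x_b$ on $\fs^f$ that correspond to eigenvectors of $\ad h$ with eigenvalues $-n_i\leqslant0$. Then restriction to the slice transforms $\cE$ into
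\[
\cE_e=\sum_{i=1}^b\Bigl(1+\frac{n_i}2\Bigr)x_i\frac\partial{\partial x_i}+\frac12h_W.
\]
Here, $h_W$ is the action of $h$ on $W$. For $A=\C$, it is the holomorphic part of this action, which affects only the first factor of $W=\bigwedge E^*\otimes\bigwedge\bar E^*$.

The operator $\cE_e$ is diagonalisable on the $W$-valued generalised functions supported at $x=0$. Since $\sum_i(n_i+1)=\dim\fs$, the largest eigenvalue of the first summand is $-\frac12(\dim\fs+b)$. The largest eigenvalue of $h_W$ is the sum of the positive weights of $h$ on $E$. A Jordan block of size $2i$ contributes $1+3+\dotsb+(2i-1)=i^2$ to this sum. On the other hand, the dual of our partition is $(k,k,k-1,k-1,\dotsc,1,1)$. The formula for the dimension of a centraliser \cite[Corollary 6.1.4]{cm} therefore gives
\[
b=\sum_{i=1}^ki^2=\text{largest eigenvalue of }h_W.
\]
It follows that $\cE+\frac12\dim\fs$ is diagonalisable on $\cC$, with eigenvalues $\leqslant0$.

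This operator, the quadratic form $\tr_A(d^2)$, and the dual Laplacian span a copy of $\mathfrak{sl}_2$ that preserves $\cC$. By (G3), the last two act locally nilpotently. Hence, $\cC$ is a sum of finite-dimensional modules, and its set of weights is symmetric about $0$. We conclude that
\[
\cE=-\tfrac12\dim\fs\quad\text{on }\cC.
\]

If $A=\C$, the same holds for the antiholomorphic Euler operator. So $T$ is invariant under all scalars of modulus one, and in particular under $-1$.

If $A=\R$, then $T_e$ belongs to the largest eigenvalue of $\cE_e$. As $h$ has no zero weight on $E$, it is a multiple of $\delta(x)\,w_+$, where $w_+\in W$ is the product of a basis of the positive weight spaces in $E^*$. Consider the element of $L$ that is $-1$ on the Jordan block of size $2$, and $1$ on its orthogonal complement. It centralises $(e,h,f)$, fixes $\delta(x)$, and changes the sign of $w_+$. Thus, $T_e=0$ for all $e$, and $T=0$.
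\end{proof}

\section{Invariant generalised superfunctions}

We can now state and prove the vanishing theorem on which everything else rests.

\subsection{The vanishing theorem}

\begin{theorem}[vanishing theorem]\label{th:vanishing}
Let $E$ be a Hermitian supermodule. Then every skew and tame generalised function on $\U(E)\times E$ or on $\fu(E)\times E$ is zero.
\end{theorem}

The proof occupies Subsection~\ref{sub:proof}. First, we derive Theorem B. A generalised function on $G$ is called \emph{$Z(\fg_\ev)$-finite} if it is annihilated by an ideal of finite codimension in $Z(\fg_\ev)$, acting by left translations.

\begin{corollary}\label{cor:B}
Let $G=\U(E)$, and let $H$ be either $G$ itself or as in \eqref{eq:pair}. Then every $Z(\fg_\ev)$-finite generalised function $T$ on $G$ that is invariant under conjugation by $H$ is fixed by $\sigma$.
\end{corollary}

\begin{proof}
Every homogeneous invariant polynomial $p$ of positive degree on $\fl$ is the symbol of a central element of $\mathfrak U(\fl_\C)$. In Koszul's description, a monic polynomial in this element annihilates all components of $T$. By (G3), we have $p(\zeta)=0$ on $\WF(T)$. Hence, $T$ is tame. So is $T'=T-\sigma^*T$, which is $H$-invariant and changes sign under $\sigma$.

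If $H=G$, then $T'\otimes1$ is skew and tame on $G\times E$, and we are done. Otherwise, let $O$ be a small open neighbourhood of $1$ in the field of $\tau$-fixed elements of $A$. By Witt's theorem, the map
\[
G\times_H(G\times O)\longrightarrow G\times E,\qquad[g,(x,t)]\longmapsto(gxg^{-1},t\,gv_0),
\]
is an isomorphism onto the open subspace over which $\form vv$ is the square of an element of $O$. Take $0\neq\chi\in\mathcal C_c^\infty(O)$. Then $T'\otimes\chi$ induces a $G$-invariant generalised function on this subspace, which extends by zero to $G\times E$. Its restriction to the slice $G\times Ov_0$ is $T'\otimes\chi$, and $\sigma$ fixes $Ov_0$ pointwise. By (G1), it is skew and tame. Theorem~\ref{th:vanishing} shows that $T'=0$.
\end{proof}

\begin{example}\label{ex:false}
The finiteness assumption cannot be omitted. Let $G=\GL(2|1,\C)$ and $H=\GL(1|1,\C)$. Write the points of $G$ as
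\[
\begin{pmatrix}x&v\\ \varphi&z\end{pmatrix},\qquad x=\begin{pmatrix}a&\beta\\ \gamma&d\end{pmatrix},\qquad\varphi=(y,\eta),
\]
where $H$ is the upper left block and $\beta,\gamma,\eta$ are odd. With $\delta$ the Dirac function on $\C$, put
\[
T=\delta(a-d)\,\gamma\bar\gamma\cdot\delta(y)\,\eta\bar\eta.
\]
Conjugation by $\mathrm{diag}(t_1,t_2)\in H_0$ multiplies the two factors by $|t_2/t_1|^2$ and $|t_1/t_2|^2$, respectively. An odd element of the Lie superalgebra of $H$ leaves $a-d$ fixed. It changes $\gamma$ by a multiple of $a-d$, $y$ by a multiple of $\eta$, and $\eta$ by a multiple of $y$, and similarly for the conjugates. So it annihilates both factors, and $T$ is $H$-invariant. But $\sigma$ interchanges $v$ and $\varphi$, so it does not preserve $\supp T=\{a=d,\ y=0\}$.
\end{example}

\subsection{Proof of Theorem \ref{th:vanishing}}\label{sub:proof}

By Proposition~\ref{prop:descent}, it is enough to treat $\fu(E)\times E$. Let $\cT(E)$ be the space of skew and tame generalised functions on this supermanifold. We show that $\cT(E)=0$ by induction on $\rk E$, for all $(A,\tau,c)$ at once. The case $E=0$ is trivial.

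Assume that $\cT(E)\neq0$. Apply Proposition~\ref{prop:descent} to any non-zero $T\in\cT(E)$. By \eqref{eq:rank} and the inductive hypothesis, we must have $B=A$. Consequently, $E$ is pure or $A$ is of orthogonal type, and
\begin{equation}\label{eq:nilp}
x\in\fu(A)+\{\text{nilpotent elements}\}\quad\text{for all }T\in\cT(E),\ (x,v)\in\supp T.
\end{equation}

\medskip\noindent
\emph{Step 1: The purely even case.} If $E_\od=0$, then there are no non-zero skew tempered generalised functions on $\fu(E)\times E$, by \cite[Theorem 2.1]{sz}. For a real reductive group acting on a smooth affine variety, the absence of equivariant tempered distributions implies the absence of all equivariant distributions \cite[Section 4]{ag-descent}. Thus, $\cT(E)=0$.

\medskip\noindent
\emph{Step 2: The purely odd case.} Let $E_\ev=0$. If $\rk E=1$, then $A$ is of unitary type, and both $L$ and $\sigma$ act trivially on $\fl=\fu(A)$. The complexification of $L$ is a torus. Its weights on $E_\C$ are $\chi_i^{\pm1}$, each with multiplicity one, where the $\chi_i$ form a basis of the character lattice. So the invariants in $\bigwedge E_\C^*$ are polynomials in the components of $\form vv$. These are fixed by $\sigma$, and hence $\cT(E)=0$.

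Let $\rk E\geqslant2$ and $T\in\cT(E)$. Integration against a test density on $\fu(A)$ gives a generalised function $T'$ on $\fs\times E$, which is invariant and changes sign under $\sigma$. By \eqref{eq:nilp}, it has nilpotent support, so it is tempered by Lemma~\ref{lem:tempered}. Let $\widehat{T'}$ be its Fourier transform along $\fs$. By (G3), every invariant constant coefficient operator on $\fs$ without constant term has a power that annihilates $\widehat{T'}$. Hence $1\otimes\widehat{T'}$ is tame. It is also skew, because $L$ and $\sigma$ preserve the trace form.

Applying \eqref{eq:nilp} to $1\otimes\widehat{T'}$, we find that $T'\in\cC$. By Proposition~\ref{prop:cusp}, we have $T'=0$ unless $(A,\tau)=(\C,\id)$. In that case, we may take $\sigma(d,v)=(-d,v)$. The proposition then says that $T'$ is fixed by $\sigma$, and again $T'=0$. Thus, $\cT(E)=0$.

\medskip\noindent
We are left with the case that $A$ is of orthogonal type and $E$ is not pure. Write $V=E_\ev\neq0$ and $\fo=\fu(V)$, and let
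\[
\Sigma=\bigcup_{T\in\cT(E)}\supp T\subseteq\fo\times\fl\times V.
\]
By \eqref{eq:nilp}, $a$ and $d$ are nilpotent for all $(a,d,v)\in\Sigma$. We have to show that $\Sigma$ is empty.

\medskip\noindent
\emph{Step 3: The vector $v$ is isotropic on $\Sigma$.} Let $v_0\in V$ be anisotropic, and put $E'=v_0^\perp$. Since $\fu(E)v_0=E'$, the subspace $\fu(E)\times A^\times v_0$ is a slice. Sending $x$ to the pair consisting of its compression to $E'$ and of $xv_0$, we get a $\U(E')$-equivariant isomorphism
\[
\fu(E)\cong\fu(E')\times E',
\]
which does not affect the variable $d$. Choose $\hat g$ so that it fixes $v_0$. Then $\sigma$ acts trivially on $A^\times v_0$. On $\fu(E')\times E'$, it acts as the map $\sigma$ of $E'$, followed by $-1\in\U(E')_0$.

Restrict $T\in\cT(E)$ to the slice, and integrate against any test density on $A^\times v_0$. By (G1) and (G2), the result lies in $\cT(E')$, which is zero by induction. Thus, $T$ vanishes on the slice. This proves that $\form vv=0$ on $\Sigma$.

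\medskip\noindent
\emph{Step 4: The elements of $\cT(E)$ are tempered.} Let $\phi_v$ be the even self-adjoint endomorphism $u\mapsto\form uvv$ of $E$. For $t\in\R$, the formula
\[
\eta_t(x,v)=\bigl((1+t\phi_v)\,x\,(1+t\phi_v),\,v\bigr)
\]
defines an automorphism of the open subspace of $\fu(E)\times E$ on which $1+t\form vv$ is invertible. It commutes with $\U(E)$ and $\sigma$. Its underlying map is the product of a diffeomorphism in the variables $(a,v)$ and the identity in $d$, so it preserves tameness. By Step 3, $\eta_t$ therefore acts on $\cT(E)$, and $\Sigma$ is stable under $\eta_t$.

Let $(a,d,v)\in\Sigma$. Then $\phi_v^2=0$, and $(1+t\phi_v)a(1+t\phi_v)$ is conjugate to $a(1+2t\phi_v)$. So the latter operator is nilpotent. From the identity
\[
\det(\lambda-a-2ta\phi_v)=\det(\lambda-a)\,\bigl(1-2t\form{(\lambda-a)^{-1}av}v\bigr),
\]
we deduce that $\form{a^kv}v=0$ for all $k\geqslant1$, and we know it for $k=0$.

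Let $\cN$ be the set of all $(a,d,v)$ with $a$, $d$ nilpotent and $\form{a^kv}v=0$ for all $k\geqslant0$. For such a triple, $v$ lies in a maximal $a$-stable isotropic subspace $P$ of $V$. The map induced by $a$ on $P^\perp/P$ is zero, since otherwise the image of its last non-zero power would allow us to enlarge $P$. Choose a complete $a$-stable flag in $P$. A one-parameter subgroup of $\U(V)$ adapted to this flag contracts $(a,v)$ to $0$. Since $d$ can be contracted by $L$, Lemma~\ref{lem:tempered} applies to $\cN$. Hence, every $T\in\cT(E)$ is tempered.

\medskip\noindent
\emph{Step 5: The wave front set.} Consider the super Fourier transform $\mathcal F$ on $\fu(E)\oplus E$ for the non-degenerate form $\str_\R(xx')+\tr_{A/\R}\form v{v'}$. It is the ordinary Fourier transform in the even variables, tensored with a linear automorphism of the Grassmann algebra of the odd ones. It commutes with infinitesimal isometries. It also commutes with even isometries, because their even parts have determinant $\pm1$ and their odd parts, being symplectic, have determinant $1$. So $\mathcal FT$ is skew for every $T\in\cT(E)$.

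Since $d$ is nilpotent on $\supp T$, (G3) shows, as in Step 2, that $\mathcal FT$ is tame. Thus, $\mathcal FT\in\cT(E)$, and on its support, $a$ is nilpotent and $v$ is isotropic. Write covectors as $(\xi,\zeta,w)\in\fo\times\fl\times V$. Applying (G3) once more, we obtain
\begin{equation}\label{eq:wf}
\xi\text{ is nilpotent and }\form ww=0\quad\text{for all }T\in\cT(E),\ (\xi,\zeta,w)\in\WF(T).
\end{equation}

\medskip\noindent
\emph{Step 6: Conormal spaces.} All tangent spaces below are $A$-subspaces, so orthogonality may be tested with the $A$-valued forms $\tr=\tr_A$ and $\form\cdot\cdot$.

Suppose that $\Sigma\neq\varnothing$. Among the $\U(V)$-orbits in the projection of $\Sigma$ to $\fo$, choose one of maximal dimension, say $\cO$. As there are only finitely many nilpotent orbits, the projection agrees with $\cO$ in a neighbourhood of $\cO$. Fix $e\in\cO$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fo$. Denote the weight spaces of $h$ by $V^i$ and $\fo^i$, and the centraliser of $e$ in $\fo$ by $\fz=[\fo,e]^\perp$.

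Apply Lemma~\ref{lem:conormal} to the submanifold $\cO\times\fl\times V$. By \eqref{eq:wf}, all elements of $\fz$ are nilpotent. Therefore, the Jordan blocks of $e$ have distinct odd sizes \cite[Theorem 6.1.3]{cm}. They give an orthogonal decomposition of the $\mathfrak{sl}_2$-module $V$. In particular,
\begin{equation}\label{eq:zero}
V^0\neq0,\quad\text{and }V^0\cap\ker f\text{ is non-degenerate of dimension}\leqslant1.
\end{equation}

Let $(e,d,v)\in\Sigma$. We first show that $v\in V^{\geqslant0}$. By Step 4, the curve $(1+t\phi_v)e(1+t\phi_v)$ lies in $\cO$ for small $t$. So its derivative $e\phi_v+\phi_ve$ is orthogonal to $\fz$, which means that $\form{\xi ev}v=0$ for all $\xi\in\fz$. Let $v'$ be the component of $v$ in one Jordan block. Take for $\xi$ the operator that is $e^{2k-1}$ on this block and $0$ on the others. We get $\form{e^{2k}v'}{v'}=0$ for all $k\geqslant1$. If the lowest weight occurring in $v'$ were $-2k<0$, then this number would be non-zero. Hence $v\in V^{\geqslant0}$.

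The filtration $V^{\geqslant i}$ depends only on $e$. For $i=0,1$, let $Z_i\subseteq\cO\times\fl\times V$ be the equivariant vector bundle over $\cO\times\fl$ whose fibre over $(e,d)$ is $V^{\geqslant i}$. A covector $(\xi,0,w)$ at $(e,d,v)\in Z_i$ is conormal to $Z_i$ if and only if $w\in V^{\geqslant1-i}$ and
\begin{equation}\label{eq:conormal}
\tr\bigl([e,\xi]\,x\bigr)+\form w{xv}=0\quad\text{for all }x\in\fo.
\end{equation}
Every $w\in V^{\geqslant1-i}$ occurs in such a covector, because $Z_i\to\cO\times\fl$ is a submersion.

We have shown that $\Sigma\subseteq Z_0$ over a neighbourhood of $\cO$. Let $(e,d,v)\in\Sigma$ and $w\in V^2$, and choose $\xi$ as in \eqref{eq:conormal}. By Lemma~\ref{lem:conormal} and \eqref{eq:wf}, $\xi$ is nilpotent. Since $\form w{xv}=0$ for $x\in\fo^{\geqslant-1}$, we have $[e,\xi]\in\fo^{\geqslant2}$. As $\ad e$ is injective on the negative weight spaces, it follows that $\xi\in\fo^{\geqslant0}$. Thus, $\xi$ preserves the filtration of $V$. It acts nilpotently on each graded piece, where $h$ acts by a scalar, so $\tr(\xi h)=0$. Taking $x=f$ in \eqref{eq:conormal}, we find
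\[
\form w{fv}=-\tr\bigl([e,\xi]f\bigr)=\tr(\xi h)=0\quad\text{for all }w\in V^2.
\]
So the component $v^0\in V^0$ of $v$ satisfies $fv^0=0$. Moreover, $\form{v^0}{v^0}=\form vv=0$ by Step 3. By \eqref{eq:zero}, we have $v^0=0$.

Hence $\Sigma\subseteq Z_1$ over a neighbourhood of $\cO$. By Lemma~\ref{lem:conormal}, every non-zero $w\in V^{\geqslant0}$ now occurs in the wave front set of some $T\in\cT(E)$. But $V^0$ is non-zero and non-degenerate, so it contains an anisotropic vector. This contradicts \eqref{eq:wf}, and Theorem~\ref{th:vanishing} is proved.\qed

\section{Application: Multiplicity one}\label{sec:mult}

It remains to pass from generalised functions to representations. We use the main theorem of Ref.~\cite{all}: for a Lie supergroup whose underlying group is real reductive with finitely many components, passing to the finite vectors for a maximal compact subgroup is an equivalence between Casselman--Wallach representations and Harish-Chandra supermodules.

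\subsection{Matrix coefficients}

Let $M$ be a finite product of supergroups $\U(E)$. The automorphism $\theta$ and the anti-automorphism $\sigma$ of $M$ are defined factor by factor. Let $\epsilon\in M_0$ act by $1$ on each $E_\ev$ and by $-1$ on each $E_\od$. It is central in $M_0$, it is fixed by $\theta$, and $\Ad(\epsilon)$ is the parity automorphism.

If $\Pi$ is an irreducible Casselman--Wallach representation of $M$, then the product of $\Pi(\epsilon)$ and the parity operator is an even involution that commutes with $M$. It is therefore equal to $\pm1$. We call $\Pi$ \emph{normalised} if $\Pi(\epsilon)$ is the parity operator. This can always be achieved by a shift of parity.

Intertwining maps between normalised representations are even, so there are no modules of type $Q$. The Harish-Chandra supermodule of $\Pi$ is simple and, by admissibility, has only scalar endomorphisms. It follows that exterior tensor products of normalised irreducible representations are normalised and irreducible.

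The \emph{contragredient} $\Pi^\vee$ is the globalisation of the dual Harish-Chandra supermodule. Let $\Pi^{-\infty}\supseteq\Pi$ be the continuous dual of $\Pi^\vee$, and let $\cA$ be the convolution superalgebra of compactly supported Berezinian densities on $M$. For $\mu\in\Pi^{-\infty}$, the map $\omega\mapsto\Pi(\omega)\mu$ is continuous from $\cA$ to $\Pi$ \cite[Section 5]{all}. For a continuous functional $\lambda$ on $\Pi$, we thus have a generalised function on $M$, given by
\[
T_{\lambda,\mu}(\omega)=\lambda\bigl(\Pi(\omega)\mu\bigr).
\]

The following lemma isolates the argument of Refs.~\cite{gk,sz-gk,all} in the form that we need.

\begin{lemma}\label{lem:gk}
Let $\Pi$ be normalised and irreducible, and let $\lambda$, $\mu$ be non-zero and even. Assume that $T_{\lambda,\mu}$ is fixed by $\sigma$. Then, for $\omega\in\cA$,
\[
\Pi(\omega)\mu=0\quad\Longleftrightarrow\quad\lambda\circ\Pi(\sigma_*\omega)=0.
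\]
Moreover, $\Pi\cong\Pi^\vee\circ\theta$.
\end{lemma}

\begin{proof}
The vectors $u\in\Pi$ with $\lambda(\Pi(\cA)u)=0$ form a proper closed invariant subspace, which must be zero. The subspace $\Pi(\cA)\mu$ is non-zero and invariant, hence dense. Therefore,
\[
\Pi(\omega)\mu=0\Longleftrightarrow T_{\lambda,\mu}(\cA*\omega)=0,\qquad
\lambda\circ\Pi(\omega)=0\Longleftrightarrow T_{\lambda,\mu}(\omega*\cA)=0.
\]
Both conditions define graded subspaces of $\cA$. Since $\sigma_*$ reverses convolutions of homogeneous elements up to sign, the first assertion follows.

Regard $\lambda$ as an element of $(\Pi^\vee)^{-\infty}$. Then $\lambda\circ\Pi(\sigma_*\omega)=0$ if and only if $\Pi^\vee(\theta_*\omega)\lambda=0$. Hence
\[
\Pi(\omega)\mu\longmapsto\Pi^\vee(\theta_*\omega)\lambda
\]
is a well-defined bijection $\Pi(\cA)\mu\to\Pi^\vee(\cA)\lambda$, which intertwines $\Pi$ with $\Pi^\vee\circ\theta$. Let $K\subseteq M_0$ be maximal compact. The bijection commutes with the $K$-isotypic projections, because these are convolutions that preserve $\cA$. On either side, the $K$-finite vectors therefore form a non-zero submodule of a simple Harish-Chandra supermodule. So these two supermodules are isomorphic, and so are their globalisations.
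\end{proof}

\begin{lemma}\label{lem:coefficient}
Let $G$ and $H$ be as in Corollary~\ref{cor:B}, and $M=G\times H$. Let $\Pi$ be a Casselman--Wallach representation of $M$. If $\lambda$ and $\mu$ are even and invariant under the diagonal copy of $H$, then $T_{\lambda,\mu}$ is fixed by $\sigma$.
\end{lemma}

\begin{proof}
The generalised function $T_{\lambda,\mu}$ is invariant under left and right translations by the diagonal. It is thus the pullback, along $(g,h)\mapsto gh^{-1}$, of a generalised function $T$ on $G$ that is invariant under conjugation by $H$. The restriction of $\Pi$ to $M_0$ is a Casselman--Wallach representation \cite[Section 4]{all}. So an ideal of finite codimension in $Z(\fg_\ev)$ annihilates $\Pi$, and $T$ is $Z(\fg_\ev)$-finite. By Corollary~\ref{cor:B}, $T$ is fixed by $\sigma$. The assertion now follows from the identity
\[
\sigma(g)\sigma(h)^{-1}=\sigma\bigl(h^{-1}(gh^{-1})h\bigr).\qedhere
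\]
\end{proof}

\subsection{Contragredients and multiplicities}

\begin{theorem}[contragredients]\label{th:dual}
Let $\pi$ be a normalised irreducible Casselman--Wallach representation of $G=\U(E)$. Then $\pi^\vee\cong\pi\circ\theta$.
\end{theorem}

\begin{proof}
Consider the representation $\Pi=\pi\mathbin{\widehat\otimes}\pi^\vee$ of $G\times G$. The canonical pairing defines non-zero even elements $\lambda$ and $\mu$ that are invariant under the diagonal. By Lemmas~\ref{lem:coefficient} and \ref{lem:gk}, we have $\Pi\cong\Pi^\vee\circ\theta$. Restricting the Harish-Chandra supermodules to the first factor, we obtain $\pi\cong\pi^\vee\circ\theta$. Since $\theta^2$ is inner, this proves the claim.
\end{proof}

\begin{theorem}[multiplicity one]\label{th:mult}
Let $(G,H)$ be as in \eqref{eq:pair}, and let $\pi$, $\rho$ be irreducible Casselman--Wallach representations of $G$ and $H$. Then the space $\mathcal B(\pi,\rho)$ of $H$-invariant continuous bilinear forms on $\pi\times\rho$ has dimension at most one.
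\end{theorem}

\begin{proof}
We may assume that $\pi$ and $\rho$ are normalised. The element $\epsilon$ of $G\times H$ lies in the diagonal copy of $H$, so all invariant forms are even. Since $\theta$ preserves $H$, Theorem~\ref{th:dual}, applied to $G$ and to $H$, gives
\begin{equation}\label{eq:same}
\mathcal B(\pi^\vee,\rho^\vee)\cong\mathcal B(\pi\circ\theta,\rho\circ\theta)=\mathcal B(\pi,\rho).
\end{equation}

Put $\Pi=\pi\mathbin{\widehat\otimes}\rho$, and suppose that $0\neq\lambda\in\mathcal B(\pi,\rho)$. Let $\mu_1$, $\mu_2$ be non-zero elements of $\mathcal B(\pi^\vee,\rho^\vee)\subseteq\Pi^{-\infty}$. By Lemmas~\ref{lem:coefficient} and \ref{lem:gk}, they have the same annihilator in $\cA$, since it is determined by $\lambda$. So $\Pi(\omega)\mu_1\mapsto\Pi(\omega)\mu_2$ is a well-defined equivariant map. As in the proof of Lemma~\ref{lem:gk}, it induces an endomorphism of the Harish-Chandra supermodule of $\Pi$, which is a scalar $t$.

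For every $\omega\in\cA$, all $K$-isotypic projections of $\Pi(\omega)(\mu_2-t\mu_1)$ are then zero, so this vector is zero. Letting $\omega$ run through an approximate identity, we get $\mu_2=t\mu_1$. In view of \eqref{eq:same}, this proves the theorem.
\end{proof}

Finally, $\Hom_H(\pi,\rho)$ embeds into $\mathcal B(\pi,\rho^\vee)$. This completes the proof of Theorem A.

\end{document}
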